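\documentclass[12pt]{amsart}

\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}

\allowdisplaybreaks

\newcommand{\ddbar}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\ep}{\epsilon}
\newcommand{\srf}{\theta_{\mathrm{srf}}}
\newcommand{\uo}{\underline{\omega}}
\newcommand{\up}{\underline{\varphi}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]

\numberwithin{equation}{section}

\begin{document}

\title[Collapsing with bounded scalar curvature]{Collapsing with bounded scalar curvature in K\"ahler geometry: \\
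{\small convergence of cscK metrics to the canonical model}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
{\footnotesize On a Calabi-Yau fibration, we show that K\"ahler metrics with bounded entropy and bounded scalar curvature have Bakry-\'Emery Ricci curvature bounded below after an arbitrarily small conformal change, uniformly as the fibres collapse. We use this to identify all their Gromov-Hausdorff limits. In particular, we prove the conjecture of Jian-Shi-Song: if the canonical bundle is semi-ample, the cscK metrics near the canonical class converge to the twisted K\"ahler-Einstein metric on the canonical model, both in the Gromov-Hausdorff sense and smoothly away from the singular fibres. We also construct cscK metrics on Calabi-Yau fibrations with arbitrary singular fibres whenever the twisted K-energy of the base is coercive.}
\end{abstract}

\maketitle

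\section{Introduction}

A lower bound for the Ricci curvature gives two kinds of information about a sequence of Riemannian manifolds. It provides compactness, and it provides estimates at every scale, such as volume doubling and gradient bounds, by which the limit can be recognized. Guo, Phong, Song and Sturm \cite{GPSS1, GPSS2, GPSS3} discovered that in K\"ahler geometry the first kind follows from an entropy bound on the volume form, even if the K\"ahler class degenerates. The second kind does not. Already on a Riemann surface, lowering the conformal factor along thin strips changes distances by a definite amount while hardly changing the area measure.

\smallskip

Three families of canonical metrics are central to this theory: collapsing Ricci-flat metrics, the K\"ahler-Ricci flow, and constant scalar curvature K\"ahler (cscK) metrics near the canonical class of a minimal model. For the first two, the limits along Calabi-Yau fibrations are now understood. Smooth convergence away from the singular fibres is due to Hein-Tosatti \cite{HT} and Hein-Lee-Tosatti \cite{HLT}. The Gromov-Hausdorff limits were identified by Song-Tian-Zhang \cite{STZ}, Sz\'ekelyhidi \cite{Sz2} and Lee-Tosatti-Zhang \cite{LTZ}. These works rely on a Ricci lower bound or on the flow equation, and neither is available for the third family.

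Jian, Shi and Song \cite{JSS} constructed these cscK metrics when $K_X$ is semi-ample, and conjectured that they converge in both senses to the canonical metric of Song-Tian \cite{ST1}. For manifolds of general type, local smooth convergence was proved by Liu \cite{Liu} and the diameter bound in \cite{GPSS1}. In general, Guo, Jian, Shi and Song \cite{GJSS} bounded the potentials, volume forms and diameters. This gives precompactness but does not determine the limit. We prove the conjecture as a consequence of a theorem about all metrics with bounded entropy and scalar curvature.

\smallskip

Here is the setting. Let $(X,\theta)$ be a compact connected K\"ahler manifold of dimension $n$. Let $f:X\to Y\subset\mathbb{P}^N$ be a holomorphic surjection with connected fibres onto a normal variety of dimension $m\ge 1$, and put $k=n-m\ge 0$. We assume that $f$ is a \emph{Calabi-Yau fibration}, meaning that a power of $K_X$ is pulled back from $Y$. Let $\chi$ be a positive multiple of the Fubini-Study form. We use the same letter for an object on $Y$ and for its pullback. There is a smooth volume form $\Omega$ on $X$ with $\int_X\Omega=1$ whose Ricci form $\beta$ is pulled back from $Y$, and
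\begin{equation}\label{beta}
-A_0\chi\le\beta\le A_0\chi
\end{equation}
for some $A_0>0$. Let $Y^\circ$ be the complement in $Y$ of the singular points and the critical values of $f$. Put $X^\circ=f^{-1}(Y^\circ)$ and $X_y=f^{-1}(y)$. On $X^\circ$ we have the semi-Ricci-flat form $\srf=\theta+\ddbar\zeta_0$, which restricts to a Ricci-flat metric on each fibre.

For $0<\ep\le 1$, let $\chi_\ep=\chi+\ep\theta$ and $V_\ep=\int_X\chi_\ep^n$. For a K\"ahler metric $\omega\in[\chi_\ep]$ we write
$$\omega=\chi_\ep+\ddbar\varphi,\quad \sup_X\varphi=0,\qquad \mu=V_\ep^{-1}\omega^n=e^F\Omega,\qquad \Ent(\mu)=\int_XF\,d\mu .$$

\begin{definition}
Given $A,K>0$, let $\cS(A,K)$ be the set of K\"ahler metrics $\omega\in[\chi_\ep]$, $0<\ep\le1$, whose scalar curvature and entropy satisfy
$$|R(\omega)|\le A,\qquad \Ent(\mu)\le K .$$
\end{definition}

The key estimate says that these metrics behave as if their Ricci curvature were bounded below.

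\begin{proposition}\label{mainprop}
There is $C=C(f,\chi,\theta,\Omega,A,K)$ such that the following hold for every $\omega\in\cS(A,K)$, with Riemannian metric $g$.
\begin{enumerate}
\item $|\varphi|+|F|+|\nabla F|+\tr_\omega\chi\le C$.

\smallskip

\item There is $Q\in C^\infty(X)$ with $0\le Q\le C$ and
$$\Delta Q\ge|\Ric(\omega)|^2-C .$$

\item For each $\delta\in(0,1]$ there is $h\in C^\infty(X)$ with $0\le h\le\delta$ such that $(X,e^{-2h}g,e^{-2h}\mu)$ satisfies the curvature-dimension condition $CD(-C/\delta,4n)$.
\end{enumerate}
\end{proposition}

The diameters are bounded as well. Hence volume doubling and the scale-invariant Poincar\'e inequality hold uniformly on $\cS(A,K)$, since both properties survive a bounded conformal change. Letting $\delta$ tend to $0$, we can identify the limits.

\begin{theorem}\label{mainthm}
Let $\omega_j\in\cS(A,K)\cap[\chi_{\ep_j}]$ with $\ep_j\to0$. After passing to a subsequence, there is a locally H\"older continuous K\"ahler metric $\omega_Y=\chi+\ddbar\varphi_Y$ on $Y^\circ$, with $\varphi_Y$ bounded, such that the following hold.
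\begin{enumerate}
\item $|\omega_j-\omega_Y-\ep_j\srf|_{\chi_{\ep_j}}\to0$ locally uniformly on $X^\circ$.

\smallskip

\item The metric completion of $(Y^\circ,\omega_Y)$ is compact, and $(X,\omega_j)$ converges to it in the Gromov-Hausdorff sense.

\smallskip

\item Suppose that the functions $R(\omega_j)$ are bounded in $C^\infty_{loc}(X^\circ)$. Then $\omega_j\to\omega_Y$ in $C^\infty_{loc}(X^\circ)$, the metrics $\ep_j^{-1}\omega_j|_{X_y}$ converge smoothly to $\srf|_{X_y}$ for $y\in Y^\circ$, and $|\Ric(\omega_j)|_{\omega_j}$ is locally uniformly bounded on $X^\circ$.
\end{enumerate}
\end{theorem}

The theorem applies to collapsing Ricci-flat metrics. By the estimates of Song-Tian \cite{ST2}, parts (1) and (2) also apply to the normalized K\"ahler-Ricci flow when $K_X$ is semi-ample. To apply it to cscK metrics we need to know that they exist and have bounded entropy. Let $\omega_{WP}=\Ric(f_*\Omega)-\beta$ be the Weil-Petersson form on $Y^\circ$, and let $\cM_0$ be the twisted K-energy of $Y$, whose definition is recalled in Section \ref{seccsck}.

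\begin{theorem}\label{existthm}
Suppose that $\cM_0$ is coercive. Then for all small $\ep>0$ the class $[\chi_\ep]$ contains a cscK metric, and all these metrics lie in one set $\cS(A,K)$. Every limit $\omega_Y$ given by Theorem \ref{mainthm} is a smooth metric on $Y^\circ$ for which $R(\omega_Y)-\tr_{\omega_Y}\omega_{WP}$ is constant.
\end{theorem}

Existence theorems of this kind were proved by Fine \cite{Fi} for submersions, by Hattori \cite{Ha} for Calabi-Yau fibrations over curves, and by Boucksom-Jonsson-Trusiani \cite{BJT} for birational morphisms. Theorem \ref{existthm} allows a base of any dimension and arbitrary singular fibres.

If $K_X$ is semi-ample, we take for $f$ the map to the canonical model and choose $\beta=-\chi$. The canonical metric $\omega_{can}=\chi+\ddbar\psi$ of \cite{ST1} is then given by the bounded smooth solution on $Y^\circ$ of
\begin{equation}\label{can}
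(\chi+\ddbar\psi)^m=e^{\psi}f_*\Omega ,
\end{equation}
and satisfies $\Ric(\omega_{can})=-\omega_{can}+\omega_{WP}$.

\begin{theorem}\label{jssthm}
Let $(X,\theta)$ be a compact K\"ahler manifold with $K_X$ semi-ample and positive Kodaira dimension. For small $\ep>0$, let $\omega_\ep$ be a cscK metric in $2\pi c_1(K_X)+\ep[\theta]$. As $\ep\to0$, the following hold.
\begin{enumerate}
\item $\omega_\ep\to f^*\omega_{can}$ in $C^\infty_{loc}(X^\circ)$.

\smallskip

\item $(X,\omega_\ep)$ converges in the Gromov-Hausdorff sense to the metric completion of $(Y^\circ,\omega_{can})$.
\end{enumerate}
\end{theorem}

This is the conjecture of \cite{JSS}. In Kodaira dimension zero the conjecture is trivial, since the metrics are rescalings of one Ricci-flat metric. The completion in (2) is known to be homeomorphic to the canonical model \cite{Sz2, LTZ}; we neither use nor reprove that fact.

\smallskip

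Part (1) of Proposition \ref{mainprop} follows the scheme of Chen-Cheng \cite{CC1}, in the variants developed in \cite{DD, GJSS, BJT, PT}. The Sobolev inequality of \cite{GPSS2, GPSS3} makes it uniform under collapsing. Our main observation is that a term discarded in that scheme gives part (2), which is a Kato-type bound for the Ricci tensor. The passage from a Kato bound to a conformal change is an idea of Carron-Mondello-Tewodrose \cite{CMT}. Once $Q$ is available, the maximum principle arguments of Tosatti \cite{To} and Tosatti-Weinkove-Yang \cite{TWY} work without a Ricci bound. Our use of the heat flow on cut-off functions is related to \cite{Sz1}. The higher order estimates come from a uniform $L^p$ estimate on collapsing products, and do not use the asymptotic expansions of \cite{HT, HLT}.

\section{Proof of Proposition \ref{mainprop}}

We write $\Delta u=g^{i\bar j}u_{i\bar j}$ and $|\nabla u|^2=g^{i\bar j}u_iu_{\bar j}$, and scale the Riemannian metric $g$ so that these are its Laplacian and its squared gradient norm. Traces are taken with respect to $\omega$, and integrals and $L^p$ norms with respect to $\mu$, unless otherwise indicated. Constants $c,C>0$ are uniform on $\cS(A,K)$. We have
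\begin{equation}\label{system}
\Ric(\omega)=\beta-\ddbar F,\qquad \Delta F=\tr\beta-R .
\end{equation}
The following three results will be used.

\begin{itemize}
\item[(a)] (H\"ormander, Tian) There is $\alpha\in(0,1]$ such that $\int e^{-\alpha u}\Omega\le C$ for every $\chi_1$-psh function $u$ with $\sup u=0$.

\smallskip

\item[(b)] (\cite{Y, EGZ, DP}) Given a smooth probability density $G>0$, the equation $(\chi_\ep+\ddbar u)^n=V_\ep G\Omega$ has a smooth $\chi_\ep$-psh solution with $\sup u=0$. For any $p>1$, $\|u\|_\infty$ is bounded in terms of $p$ and $\|G\|_{L^p(\Omega)}$, independently of $\ep$.

\smallskip

\item[(c)] (\cite{GPSS1, GPSS2, GPSS3}) If $|F|\le C$, then there are uniform constants $q>1$ and $C'$ such that $\operatorname{diam}(X,\omega)\le C'$ and
\begin{equation}\label{sob}
\|u\|_{2q}^2\le C'\big(\|\nabla u\|_2^2+\|u\|_2^2\big),\qquad \mu(B(x,r))\ge r^{C'}/C'
\end{equation}
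for all $u\in C^1(X)$, $x\in X$ and $0<r\le1$.
\end{itemize}

\begin{lemma}\label{c0}
$|\varphi|+|F|\le C$.
\end{lemma}

\begin{proof}
The number $b=\int\sqrt{1+F^2}$ lies in $[1,K+2]$. Solve
$$(\chi_\ep+\ddbar\psi)^n=b^{-1}\sqrt{1+F^2}\,\omega^n,\qquad \sup\psi=0 .$$
Put $\lambda=A_0+2$ and $v=\frac\alpha2\psi-\lambda\varphi$. By (\ref{beta}), (\ref{system}) and the arithmetic-geometric mean inequality,
$$\Delta(F+v)\ge\tfrac{n\alpha}{2}\big(|F|/b\big)^{1/n}-n\lambda-A .$$
So $F\le C$ at a maximum point of $F+v$, and therefore
\begin{equation}\label{Fv}
F\le C+\max v-v\quad\text{on }X .
\end{equation}

Next let $\rho$ be the solution in (b) for the probability density $G$ proportional to $e^{-\alpha\varphi/2}$. By (a) and (b), $-C_1\le\rho\le0$ for a uniform $C_1\ge1$. Let $x$ be a maximum point of $v+\rho/C_1$. Then $v(x)\ge\max v-1$, so $F(x)\le C$ by (\ref{Fv}). The Hessian inequality at $x$ gives $\chi_\ep+\ddbar\rho\le C_1\lambda\,\omega$, so $G(x)\le Ce^{F(x)}\le C$. It follows that $-\varphi(x)\le C$, and
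$$\max v\le1+v(x)\le1-\lambda\varphi(x)\le C .$$
Now (\ref{Fv}) gives $F\le C-\frac\alpha2\psi$, and $e^F$ is bounded in $L^2(\Omega)$ by (a). By (b), both $\varphi$ and $\psi$ are bounded. Hence $F\le C$.

Finally, let $\rho_0$ be the solution in (b) for $G=1$. Then
$$\Delta\big(F+(A_0+1)\varphi-\rho_0\big)\le C-\tr(\chi_\ep+\ddbar\rho_0)\le C-ne^{-F/n},$$
and the minimum principle gives $F\ge-C$.
\end{proof}

In particular (c) applies. Put $T=\tr\chi$ and $S=1+T$. Then $|\Delta F|\le CS$ and $\Delta\varphi\le n-T$. The Chern-Lu inequality for $f:X\to\mathbb{P}^N$, together with (\ref{beta}) and (\ref{system}), gives
\begin{equation}\label{chernlu}
\Delta S\ge\frac{|\nabla S|^2}{S}-\langle\ddbar F,\chi\rangle-CS^2 .
\end{equation}

\begin{lemma}\label{lp}
$\|S\|_p\le C_p$ for every $p<\infty$.
\end{lemma}

\begin{proof}
Consider the operator
$$\mathcal Pu=T\Delta u-\langle\ddbar u,\chi\rangle=P^{i\bar j}u_{i\bar j},$$
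and write $P(u,v)=\operatorname{Re}P^{i\bar j}u_iv_{\bar j}$. We have $0\le P(u,u)\le T|\nabla u|^2$. Since $\chi$ is closed, $P$ is divergence free, so $\int v\,\mathcal Pu=-\int P(u,v)$. Since $\ddbar\varphi\le\omega$, we also have $\mathcal P\varphi\le(n-1)T$. By (\ref{chernlu}),
$$\Delta\log S\ge S^{-1}\mathcal PF-CS .$$
Let $p\ge1$, $\Psi=pF+\lambda\varphi$ and $w=\log S-\Psi$, where $\lambda$ is large depending on $p$. Using $p\,\mathcal PF=\mathcal P\Psi-\lambda\mathcal P\varphi$, we obtain
$$\Delta w\ge\frac{\mathcal P\Psi}{pS}+S-C_p .$$
We multiply by $e^{pw}$ and integrate. The left side becomes $-p\int e^{pw}|\nabla w|^2$. Because $e^{pw}/S=e^{(p-1)w-\Psi}$, the first term on the right becomes
$$\frac1p\int\frac{e^{pw}}{S}\big(P(\Psi,\Psi)-(p-1)P(w,\Psi)\big)\ge-\frac{(p-1)^2}{4p}\int e^{pw}|\nabla w|^2 .$$
Hence $\int e^{pw}(S-C_p)\le0$. As $\Psi$ is bounded, $\int S^{p+1}\le C_p\int S^p$, and H\"older's inequality finishes the proof.
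\end{proof}

We need Moser iteration in the following form.

\begin{lemma}\label{moser}
There is $p_0=p_0(q)$ with the following property. Let $u\ge1$ be a smooth function and $W$ a smooth vector field such that $\Delta u\ge\dv W-b^2u$ and $|W|\le bu$ for some function $b\ge0$. Then $\sup u\le C\|u\|_1$, where $C$ also depends on an upper bound for $\|b\|_{p_0}$.
\end{lemma}

\begin{proof}
Testing with $u^{s-1}$ for $s\ge2$ gives $\int|\nabla u^{s/2}|^2\le s^2\int b^2u^s$. Fix $r\in(1,q)$ and let $p_0=2r/(r-1)$. H\"older's inequality and (\ref{sob}) give $\|u\|_{sq}\le(Cs^2)^{1/s}\|u\|_{sr}$. By iteration,
$$\sup u\le C\|u\|_{2r}\le C(\sup u)^{1-\frac1{2r}}\|u\|_1^{\frac1{2r}}. \qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{mainprop}]
(1) Following \cite{CC1}, let $U=e^{F/2}|\nabla F|^2$, and put $W=2e^{F/2}(\Delta F)\nabla F$. In the Bochner formula for $U$, the term $-F_{i\bar j}F_jF_{\bar i}$ coming from (\ref{system}) is cancelled by the derivative of the weight. In a unitary frame the result is
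\begin{align*}
e^{-F/2}(\Delta U-\dv W)={}&\big|F_{ij}+\tfrac12F_iF_j\big|^2+|F_{i\bar j}|^2+\beta_{i\bar j}F_jF_{\bar i}\\
&-\tfrac12|\nabla F|^2\Delta F-2(\Delta F)^2 .
\end{align*}
Consequently
\begin{equation}\label{boch}
\Delta U\ge c\,|\ddbar F|^2+\dv W-CS(U+S),\qquad |W|\le CS\sqrt U .
\end{equation}
We add (\ref{chernlu}) and use $\langle\ddbar F,\chi\rangle\le c|\ddbar F|^2+CS^2$. Then $u=U+S$ satisfies the hypotheses of Lemma \ref{moser} with $b=CS$. Moreover $\|u\|_1\le C$, because $\int|\nabla F|^2=-\int F\Delta F\le C$. By Lemma \ref{lp}, $u\le C$.

\smallskip

(2) We now know that $|W|+|\beta|\le C$. So (\ref{boch}) and (\ref{system}) give
$$\Delta U\ge c\,|\Ric|^2+\dv W-C .$$
Solve $\Delta v-v=\dv W$. Testing with $v$ gives $\|v\|_2\le C$. The function $u=\sqrt{1+v^2}$ satisfies
$$\Delta u=\frac{v^2}{u}+\dv\Big(\frac vuW\Big)+\frac{|\nabla v|^2-\langle\nabla v,W\rangle}{u^3}\ge\dv\Big(\frac vuW\Big)-C .$$
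Thus $|v|\le C$ by Lemma \ref{moser}, and we take $Q=c^{-1}(U-v+C)$.

\smallskip

(3) The weighted Laplacian of $(X,e^{-2h}g,e^{-2h}\mu)$ is $L=e^{2h}\Delta$, with $\Gamma(u)=e^{2h}|\nabla u|^2$. Its form $\Gamma_2(u)=\frac12L\Gamma(u)-\Gamma(u,Lu)$ is given by
\begin{align*}
e^{-4h}\Gamma_2(u)={}&|\Hess u|^2+\Ric_g(\nabla u,\nabla u)+(\Delta h+2|\nabla h|^2)|\nabla u|^2\\
&+4\Hess u(\nabla h,\nabla u)-2\langle\nabla h,\nabla u\rangle\Delta u .
\end{align*}
The last line is at least $-\frac12|\Hess u|^2-a|\nabla h|^2|\nabla u|^2$, where $a=\frac12(4+2\sqrt{2n})^2$. Hence
$$\Gamma_2(u)\ge\frac{(Lu)^2}{4n}+e^{2h}\big(\Delta h-a|\nabla h|^2-|\Ric|\big)\Gamma(u).$$
Let $C_2$ be the upper bound for $Q$, and choose $h=-\frac1a\log\big(1-\frac{\delta Q}{2C_2}\big)$. Then $0\le h\le\delta$ and
$$\Delta h-a|\nabla h|^2=\frac{\delta\,\Delta Q}{a(2C_2-\delta Q)}\ge c\delta|\Ric|^2-C\delta\ge|\Ric|-\frac C\delta .$$
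Therefore $\Gamma_2(u)\ge\frac1{4n}(Lu)^2-\frac C\delta\Gamma(u)$, which is the condition $CD(-C/\delta,4n)$.
\end{proof}

\section{Proof of Theorem \ref{mainthm}}

We usually omit the index $j$. In local estimates, constants may also depend on a compact set $\cK\subset Y^\circ$, and $o(1)$ denotes a quantity tending to $0$ uniformly over $\cK$. Let $c_k=\int_{X_y}\theta^k$ and $V_0=\int_Y\chi^m$. Then
$$V_\ep=\tbinom nkc_kV_0\,\ep^k(1+O(\ep)).$$
Since $\beta$ vanishes on the fibres, $\srf^k\wedge f^*(f_*\Omega)=c_k\Omega$. We normalize $\zeta_0$ to have mean zero on each fibre with respect to $\theta^k$. On $Y^\circ$ define
$$\up=c_k^{-1}f_*(\varphi\,\theta^k),\qquad \uo=\chi+\ddbar\up=c_k^{-1}f_*\big((\omega-\ep\theta)\wedge\theta^k\big).$$
With $\zeta=(\varphi-\up)/\ep$ we have
\begin{equation}\label{split}
\omega=\uo+\ep(\theta+\ddbar\zeta).
\end{equation}
Since $\omega\ge c\chi$, we have $\uo\ge(c-C\ep)\chi$ on $\cK$. If $k=0$, the fibres are points and $\zeta=\zeta_0=0$.

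\subsection{Convergence away from the singular fibres}

\begin{lemma}\label{equiv}
Over $\cK$ we have $C^{-1}\chi_\ep\le\omega\le C\chi_\ep$ and $|\zeta|+|\nabla\varphi|\le C$.
\end{lemma}

\begin{proof}
We have $\omega^k\wedge\chi^m\le C\omega^n\le C\ep^k\Omega$. So on each fibre the metric $\theta+\ddbar\zeta$ has volume form at most $C\theta^k$, and Yau's $C^0$ estimate \cite{Y} on the fibres gives $|\zeta|\le C$. By (\ref{split}), $\Delta\zeta\le C/\ep-\tr\theta$. The Chern-Lu inequality gives
$$\Delta\log\tr\theta\ge-|\Ric|-C_3\tr\theta .$$
Let $\eta$ be a smooth cut-off function on $Y^\circ$ equal to $1$ on $\cK$. Since $T\le C$, we have $\Delta\log\eta^2\ge-C\eta^{-2}$. Therefore
$$\Delta\big(\log(\ep\eta^2\tr\theta)+Q-(C_3+1)\zeta\big)\ge\tr\theta-C\ep^{-1}-C\eta^{-2}.$$
The maximum principle gives $\ep\eta^2\tr\theta\le C$. Thus $\omega\ge C^{-1}\chi_\ep$ over $\cK$, and the upper bound follows from $\omega^n\le C\chi_\ep^n$.

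It follows that $|\uo|_\chi\le C$, so $\up$ is locally bounded in $C^1$. By (\ref{split}), $\ddbar\zeta$ is bounded with respect to $\ep^{-1}\chi_\ep$. These metrics have uniformly bounded geometry over $\cK$, so $|\nabla(\ep\zeta)|\le C\sqrt\ep$.
\end{proof}

By this lemma and the bound on $|\nabla F|$, along a subsequence $\varphi$ and $F$ converge locally uniformly to bounded, locally Lipschitz functions $\varphi_Y$ and $F_Y$ on $Y^\circ$. The form $\omega_Y=\chi+\ddbar\varphi_Y$ satisfies $c\chi\le\omega_Y\le C\chi$ on $\cK$. For $\eta\in C_c^\infty(Y^\circ)$, integration by parts gives
$$\int\eta\big(\omega^n-(\uo+\ep\theta)^n\big)=\ep\sum_{a=0}^{n-1}\int\zeta\,\ddbar\eta\wedge\omega^a\wedge(\uo+\ep\theta)^{n-1-a}=O(\ep V_\ep).$$
Hence $\int\eta\,d\mu=V_0^{-1}\int_Y\eta\,\uo^m+O(\ep)$. By the Bedford-Taylor convergence theorem,
\begin{equation}\label{limma}
\omega_Y^m=V_0\,e^{F_Y}f_*\Omega\quad\text{on }Y^\circ .
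\end{equation}

We recall two results. First, a bounded psh function with bounded Laplacian, whose Monge-Amp\`ere density is positive and Lipschitz, satisfies an interior $C^{2,\gamma}$ estimate for some $\gamma\in(0,1)$ \cite{Wa}. In particular $\varphi_Y\in C^{2,\gamma}_{loc}(Y^\circ)$. Second, let $M$ be a compact Ricci-flat K\"ahler manifold. A Ricci-flat K\"ahler form on $\mathbb{C}^m\times M$ which is uniformly equivalent and $d$-cohomologous to the product form is parallel for the product metric \cite{He, LLZ}.

\begin{lemma}\label{fibre}
$|\omega-\uo-\ep\srf|_{\chi_\ep}=o(1)$.
\end{lemma}

\begin{proof}
We may assume $k\ge1$. The form in question is $\ep\ddbar(\zeta-\zeta_0)$. Suppose that its norm stays bounded below at points over $y_j\to y\in\cK$. Trivialize $f$ smoothly near $y$, with fibre $M=X_y$. Pull back by $(z,x)\mapsto(y_j+\sqrt{\ep_j}z,x)$, and multiply $\omega$, $\uo$ and $\chi_\ep$ by $\ep_j^{-1}$. The complex structures and the reference metrics converge smoothly to products on $\mathbb{C}^m\times M$.

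The rescaled metrics $\ep_j^{-1}\omega_j$ are uniformly equivalent to the reference metrics. Their volume forms are uniformly Lipschitz and converge to a constant multiple of the Ricci-flat product volume form. Applying \cite{Wa} to local potentials, we find that they are locally bounded in $C^\gamma$. A subsequence converges to a Ricci-flat K\"ahler form $\omega'$, which is smooth by elliptic regularity. By the second result above, $\omega'$ is parallel. Its restriction to each fibre is cohomologous to $\srf|_M$, hence equal to it.

The rescaled forms $\ep_j^{-1}\uo_j$ are fibre integrals, so they too are bounded in $C^\gamma$. By (\ref{split}) and Schauder estimates, $\zeta_j-\zeta_0$ is locally bounded in $C^{2,\gamma}$. Any limit is pluriharmonic with mean zero on each fibre, so it vanishes. Thus $\zeta_j-\zeta_0\to0$ in $C^2_{loc}$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm} (1)]
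It remains to show that $\uo\to\omega_Y$ locally uniformly. By Lemma \ref{fibre} and (\ref{limma}),
\begin{equation}\label{dettr}
\uo^m=(1+o(1))\,\omega_Y^m,\qquad \tr_\omega\kappa=\tr_{\uo}\kappa+o(1),
\end{equation}
uniformly for $(1,1)$-forms $\kappa$ on the base with $|\kappa|_\chi\le C$.

Fix $y_0\in\cK$ and coordinates $z$ centered at $y_0$. Let $\omega^\flat$ be the constant form $\omega_Y(y_0)$. By Taylor's formula we can write $\omega^\flat=\chi+\ddbar\varphi^\flat$ with $|\varphi_Y-\varphi^\flat|\le C|z|^{2+\gamma}$. The function $\tau=\tr_\omega\omega^\flat$ satisfies $\tau\le C_4$. Since $\omega^\flat$ is flat, $\Delta\tau\ge-C|\Ric|$. By (\ref{dettr}), $\Delta(\up-\varphi^\flat)=m-\tau+o(1)$. For fixed small $r$, consider over $\{|z|\le r\}$ the function
$$H=\tau+r^2Q-r^{-2-\gamma/2}(\up-\varphi^\flat)-(C_4+1)r^{-2}|z|^2 .$$
Since $r^2|\Ric|^2-C|\Ric|\ge-Cr^{-2}$, we have
$$\Delta H\ge r^{-2-\gamma/2}(\tau-m-o(1))-Cr^{-2}.$$
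The two middle terms of $H$ are $O(r^{\gamma/2})+o(1)$. So the maximum of $H$ is attained in the interior, and there $\tau\le m+Cr^{\gamma/2}+o(1)$. The same bound therefore holds on $X_{y_0}$, uniformly in $y_0$. As $r$ is arbitrary, $\tr_{\uo}\omega_Y\le m+o(1)$.

The eigenvalues of $\omega_Y$ with respect to $\uo$ thus have product $1+o(1)$ and sum at most $m+o(1)$. They must all tend to $1$.
\end{proof}

\subsection{Gromov-Hausdorff convergence}

Choose homogeneous polynomials $s_i$ of equal degree whose common zero set is $Y\setminus Y^\circ$. Adding a constant to a small multiple of $\log\sum|s_i|^2_{FS}$, we get a $\chi$-psh function $\sigma\le0$ that is smooth on $Y^\circ$ and tends to $-\infty$ along $Y\setminus Y^\circ$. The functions $\eta_l=\min\{1,(2+\sigma/l)_+\}$ have compact support in $Y^\circ$, and they equal $1$ on any given compact subset for large $l$. Since $\Delta\sigma\ge-T$ and $\int T\le n$,
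\begin{equation}\label{cutoff}
\int|\nabla\eta_l|^2\le-\frac1{l^2}\int(\sigma+2l)_+\Delta\sigma\le\frac{2n}{l}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{mainthm} (2)]
Let $d_j$ be the distance of $(X,\omega_j)$, and $d_Y$ the length distance of $(Y^\circ,\omega_Y)$. Fix $x,x'\in X^\circ$, lying over $y,y'$. By part (1), lifting paths from $Y^\circ$ and closing them up inside a fibre gives $\limsup d_j(x,x')\le d_Y(y,y')$. For the reverse inequality we must exclude shortcuts near the singular fibres.

Let $u=\min\{d_Y(y,\cdot),d_Y(y,y')\}$ and $v=(\eta_lu)\circ f$, with $l$ large. By part (1), $\omega_j\ge(1-o(1))\omega_Y$ on the support of $v$. So almost everywhere
$$|\nabla v|\le1+o(1)+C|\nabla\eta_l| .$$
Fix $\delta$, put $\kappa=C/\delta$, and let $H_t$ be the heat semigroup of the weighted manifold in Proposition \ref{mainprop} (3). The Bakry-\'Emery gradient estimate \cite{BGL} gives $|\nabla H_tv|\le e^{\delta+\kappa t}H_t|\nabla v|$. The Dirichlet form is unchanged by the conformal change, so (\ref{sob}) gives $\|H_t\|_{L^2\to L^\infty}\le C_t$ independently of $j$. By (\ref{cutoff}), on all of $X$,
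\begin{equation}\label{lip}
|\nabla H_tv|\le e^{\delta+\kappa t}\big(1+o(1)+C_tl^{-1/2}\big).
\end{equation}

Let $d'$ be the distance from $x$ in the metric $e^{-2h}g$. Laplacian comparison gives $Ld'^2\le12n+\kappa d'^2$ as distributions. Hence $H_t(d'^2)(x)\le24nt$ when $\kappa t\le1$. The maps $f:(X,\omega_j)\to\mathbb{P}^N$ are uniformly Lipschitz, and $\eta_lu$ is bounded and equals the Lipschitz function $u$ near $y$. So $|v-v(x)|\le Cd'$ on $X$, with $C$ independent of $j$, $l$ and $\delta$. It follows that $|H_tv(x)-v(x)|\le C\sqrt t$, and likewise at $x'$. Combining this with (\ref{lip}),
$$d_Y(y,y')=v(x')-v(x)\le e^{\delta+\kappa t}\big(1+C_tl^{-1/2}\big)\liminf_jd_j(x,x')+C\sqrt t .$$
Let $l\to\infty$, then $t\to0$, and then $\delta\to0$. We conclude that $d_j(x,x')\to d_Y(y,y')$. The convergence is locally uniform on $X^\circ\times X^\circ$ by Lemma \ref{equiv}.

Now let $r>0$. Since $\mu_j\le C\Omega$, the volume bound in (\ref{sob}) yields a compact set $\cK\subset Y^\circ$ such that $f^{-1}(\cK)$ is $r$-dense in $(X,d_j)$ for all $j$. Passing to the limit, $\cK$ is $r$-dense in $(Y^\circ,d_Y)$. The surjection $f^{-1}(\cK)\to\cK$ has distortion tending to $0$. This proves both the compactness of the completion and the convergence.
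\end{proof}

\subsection{Higher order estimates}

Fix $y_0\in Y^\circ$, a coordinate ball $B\subset\mathbb{C}^m$ centered at $y_0$, and a smooth trivialization $f^{-1}(B)\cong B\times M$ with $M=X_{y_0}$. In this subsection all function spaces refer to a fixed metric on $B\times M$. Let $\partial_a$ be the real coordinate fields on $B$, and let $e_i$ be a finite family of vector fields spanning $TM$. We collect the weighted derivatives of a function into the vector
$$D_\ep u=\big(\partial_a\partial_bu,\ \ \ep^{-1/2}\partial_ae_iu,\ \ \ep^{-1}e_ie_lu,\ \ \ep^{-1}e_iu\big).$$
If $\xi$ is one of the fields $\partial_a$, $e_i$, then
\begin{equation}\label{comm}
[\xi,D_\ep]=C_\xi D_\ep,\qquad |\nabla(\xi u)|_\omega\le C|D_\ep u|,
\end{equation}
where $C_\xi$ is a smooth matrix independent of $\ep$. The point is that $\xi$ carries no weight, so each differentiation of the equations will gain a derivative in the fixed metric.

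Let $\Lambda_\ep$ be the automorphism of the algebra of forms which fixes $T^*B$ and multiplies $T^*M$ by $\ep^{-1/2}$. We claim that
\begin{equation}\label{Lep}
\Lambda_\ep(\ddbar u)=L_\ep D_\ep u,\qquad L_\ep=L^{(0)}+\sqrt\ep\,L^{(1)}+\ep L^{(2)},
\end{equation}
with smooth coefficients $L^{(i)}$ independent of $\ep$. Indeed, $\ddbar u$ is a constant multiple of $d(du\circ J)$. Since $f$ is holomorphic,
$$du\circ J=d_Bu\circ J_B+d_Mu\circ J,$$
where $J_B$ is constant. Thus the first order terms of $\ddbar u$ involve only the $e_iu$. The terms $\partial_a\partial_bu$ occur only in the $\Lambda^2T^*B$ component, and the terms $\partial_ae_iu$ do not occur in the $\Lambda^2T^*M$ component. This proves (\ref{Lep}). It also shows that $L^{(0)}$ over $z\in B$ is the coefficient for the product complex structure $J_B\oplus J|_{X_z}$.

Put $\tilde\omega=\Lambda_\ep\omega=\Lambda_\ep\chi_\ep+L_\ep D_\ep\varphi$. The forms $\Lambda_\ep\chi_\ep$ are bounded in $C^\infty$, and $\Lambda_\ep\beta=\beta$. By part (1), $\tilde\omega$ converges uniformly to the nondegenerate form $\omega_Y(z)+\srf|_{X_z}$. Writing $\tr_{\tilde\omega}\kappa=n\kappa\wedge\tilde\omega^{n-1}/\tilde\omega^n$, we have $\Delta u=\tr_{\tilde\omega}(L_\ep D_\ep u)$, and our equations read
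\begin{equation}\label{scaled}
\tilde\omega^n=\ep^{-k}V_\ep\,e^F\Omega,\qquad \tr_{\tilde\omega}(L_\ep D_\ep F-\beta)=-R .
\end{equation}

\begin{lemma}\label{cz}
For each $p\in(1,\infty)$ there are $r,C>0$ such that for all large $j$ and all smooth $u$,
$$\|D_\ep u\|_{L^p(B_r\times M)}\le C\big\|\,|\Delta u|+|\nabla u|_\omega+|u|\,\big\|_{L^p(B_{2r}\times M)} .$$
\end{lemma}

\begin{proof}
Let $\Delta_z$ and $\Delta_M$ be the Laplacians of the flat metric $\omega_Y(y_0)$ and of $\srf|_M$. We first show that for $u\in C_c^\infty(\mathbb{C}^m\times M)$,
\begin{equation}\label{model}
\|D_\ep u\|_p\le C\|(\Delta_z+\ep^{-1}\Delta_M)u\|_p .
\end{equation}
Rescaling $z$ reduces this to $\ep=1$. Write $u=u_0+u_1$, where $u_0$ is the fibrewise mean. For $u_0$, the estimate is the Calder\'on-Zygmund inequality. On functions with fibrewise mean zero, the semigroup $e^{t\Delta_z}e^{t\Delta_M}$ decays exponentially in $L^p$. Hence $\|u_1\|_p\le C\|(\Delta_z+\Delta_M)u_1\|_p$. Summing the interior $W^{2,p}$ estimates over unit balls then gives (\ref{model}) for $u_1$.

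By (\ref{Lep}) and the uniform convergence of $\tilde\omega$, for any $\delta>0$ we have
$$|\Delta u-(\Delta_z+\ep^{-1}\Delta_M)u|\le\delta|D_\ep u|\quad\text{on }B_{2r}\times M,$$
provided $r$ is small and $j$ is large. So (\ref{model}) holds with $\Delta$ on the right for functions supported in $B_{2r}\times M$. We apply this to $\eta(z)u$, where $\eta$ is a cut-off function.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm} (3)]
We show by induction on $l$ that $D_\ep\varphi$ and $D_\ep F$ are bounded in $W^{l,p}_{loc}$ for every $p<\infty$. The functions $\varphi$ and $F$, their gradients and their Laplacians are locally bounded. So the case $l=0$ follows from Lemma \ref{cz}.

Assume the assertion for $l-1$, and let $Z$ be a product of $l$ of the fields $\partial_a$, $e_i$. By (\ref{comm}) and the induction hypothesis, $Z\varphi$, $ZF$, $|\nabla Z\varphi|_\omega$ and $|\nabla ZF|_\omega$ are bounded in every $L^p_{loc}$.

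Apply $Z$ to the logarithm of the first equation in (\ref{scaled}), working in local coordinates. By (\ref{comm}), $\Delta(Z\varphi)-ZF$ is a polynomial in the derivatives of $D_\ep\varphi$ of order at most $l-1$. Its coefficients are bounded, because $\tilde\omega$ and its inverse are. By H\"older's inequality, $\Delta(Z\varphi)$ is bounded in every $L^p_{loc}$. Lemma \ref{cz} and (\ref{comm}) then bound $D_\ep\varphi$ in $W^{l,p}_{loc}$.

Next apply $Z$ to the second equation. It shows that $\Delta(ZF)+ZR$ is a polynomial, with bounded coefficients, in the derivatives of $D_\ep\varphi$ of order at most $l$ and those of $D_\ep F$ of order at most $l-1$. So Lemma \ref{cz} bounds $D_\ep F$ in $W^{l,p}_{loc}$, and the induction is complete.

By Sobolev embedding, $\tilde\omega$ and $\Lambda_\ep\Ric(\omega)=\beta-L_\ep D_\ep F$ are bounded in $C^\infty_{loc}$. Together with part (1), this gives all the assertions.
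\end{proof}

\section{Proof of Theorems \ref{existthm} and \ref{jssthm}}\label{seccsck}

For a $\chi_\ep$-psh function $\varphi$ of finite energy, let $\omega_\varphi=\chi_\ep+\ddbar\varphi$ and $\MA_\ep(\varphi)=V_\ep^{-1}\omega_\varphi^n$. For a smooth closed $(1,1)$-form $\kappa$, define
\begin{align*}
E_\ep(\varphi)&=\frac1{(n+1)V_\ep}\sum_{a=0}^n\int\varphi\,\omega_\varphi^a\wedge\chi_\ep^{n-a},\\
E_\ep^\kappa(\varphi)&=\frac1{V_\ep}\sum_{a=0}^{n-1}\int\varphi\,\kappa\wedge\omega_\varphi^a\wedge\chi_\ep^{n-1-a}.
\end{align*}
Up to an additive constant, the K-energy is
$$\cM_\ep(\varphi)=\Ent(\MA_\ep(\varphi))+\bar R_\ep E_\ep(\varphi)-E_\ep^\beta(\varphi),\qquad \bar R_\ep=\frac n{V_\ep}\int\beta\wedge\chi_\ep^{n-1}.$$
Replacing $(X,n,\chi_\ep,\Omega)$ by $(Y,m,\chi,f_*\Omega)$ in these formulas defines $\MA_0$, $E_0$, $E_0^\beta$, $\bar R_0$ and $\cM_0$ on the finite energy class $\mathcal E^1(Y,\chi)$. We call $\cM_0$ \emph{coercive} if there are $a_0,b_0>0$ such that
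\begin{equation}\label{coer}
\cM_0(\psi)\ge-a_0E_0(\psi)-b_0\quad\text{for all }\psi\in\mathcal E^1(Y,\chi)\text{ with }\sup\psi=0 .
\end{equation}

We have $|\bar R_\ep|\le nA_0$ and $\bar R_\ep\to\bar R_0$. If $\psi$ is a smooth $\chi$-psh function on $Y$, expanding $(\chi+\ddbar\psi+\ep\theta)^n$ in powers of $\ep$ shows that $E_\ep(\psi)$, $E_\ep^\beta(\psi)$ and $\int\psi\MA_\ep(\psi)$ converge to their counterparts on $Y$. The next lemma is a collapsing version of the compactness argument used in \cite{BJT}.

\begin{lemma}\label{lsc}
Let $\ep_j\to0$, and let $\varphi_j$ be smooth K\"ahler potentials for $\chi_{\ep_j}$ with $\sup\varphi_j=0$. Suppose that the measures $\mu_j=\MA_{\ep_j}(\varphi_j)$ satisfy $\Ent(\mu_j)\le K$. Then there is $\psi\in\mathcal E^1(Y,\chi)$ with $\sup\psi=0$ such that, along a subsequence,
$$E_{\ep_j}(\varphi_j)\to E_0(\psi),\qquad \liminf\cM_{\ep_j}(\varphi_j)\ge\cM_0(\psi).$$
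\end{lemma}

\begin{proof}
Jensen's inequality gives, for any function $u\ge0$,
\begin{equation}\label{jensen}
\int u\,d\mu_j\le K+\log\int e^u\Omega .
\end{equation}
By (a), it follows that $E_{\ep_j}(\varphi_j)\ge\int\varphi_jd\mu_j\ge-C$.

We first show that $\int e^{-\alpha p\varphi_j}\Omega\le C_p$ for every $p\ge1$ (compare \cite{DGL}). Choose $s$, independent of $j$, with $\mu_j(\varphi_j<-s)\le p^{-n}/4$. There is then a smooth $G>0$ with $\int G\,d\mu_j=1$ and $G>p^n$ on $\{\varphi_j\le-s-1\}$. Solve $\MA_{\ep_j}(\rho)=G\mu_j$ with $\sup\rho=0$. At a maximum point of $\rho-p\varphi_j$ we have $\omega_\rho\le p\,\omega_{\varphi_j}$, so $G\le p^n$ and $\varphi_j>-s-1$ there. Hence $-p\varphi_j\le-\rho+p(s+1)$ on $X$, and (a) gives the claim.

Along a subsequence, $\mu_j$ converges weakly to a measure $\mu$ of finite entropy, and $\varphi_j$ converges in $L^1$ to a $\chi$-psh function with supremum $0$. This function is constant on the fibres, so it descends to a $\chi$-psh function $\psi$ on $Y$. By \cite{CGZ} there are smooth $\chi$-psh functions $\psi_l$ decreasing to $\psi$. By the claim and uniform integrability,
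$$\lim_l\lim_j\int e^{p|\varphi_j-\psi_l|}\Omega=1\quad\text{for every }p .$$
Applying (\ref{jensen}) to $p|\varphi_j-\psi_l|$ and letting $p\to\infty$, we obtain
\begin{equation}\label{pairing}
\int\varphi_j\,d\mu_j\to\int\psi\,d\mu .
\end{equation}

Hartogs' lemma gives $\varphi_j\le\psi_l+o(1)$ for each $l$. So $\limsup E_{\ep_j}(\varphi_j)\le E_0(\psi_l)$ for all $l$, and in particular $\psi\in\mathcal E^1(Y,\chi)$. On the other hand, the concavity of $E_{\ep_j}$ and (\ref{pairing}) give
$$\liminf E_{\ep_j}(\varphi_j)\ge E_0(\psi')+\int(\psi-\psi')\,d\mu$$
for every smooth $\chi$-psh function $\psi'$ on $Y$. Taking $\psi'=\psi_l$, we find that $E_{\ep_j}(\varphi_j)\to E_0(\psi)$. The same inequality now shows that $\psi$ maximizes the functional $E_0(\psi')-\int\psi'\,d\mu$, first among smooth $\psi'$ and then, by approximation, on $\mathcal E^1(Y,\chi)$. The variational principle of \cite{BBGZ}, applied on a resolution of $Y$, gives $\MA_0(\psi)=f_*\mu$. Relative entropy is lower semicontinuous and does not increase under push-forward. So $\liminf\Ent(\mu_j)$ is at least the entropy of $\MA_0(\psi)$ relative to $f_*\Omega$.

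It remains to show that $\limsup E^\beta_{\ep_j}(\varphi_j)\le E_0^\beta(\psi)$. Since $\beta+A_0\chi_\ep\ge0$, the functional
$$E_\ep^{\beta+A_0\chi_\ep}(\varphi)=E_\ep^\beta(\varphi)+A_0\Big((n+1)E_\ep(\varphi)-\int\varphi\MA_\ep(\varphi)\Big)$$
is increasing in $\varphi$. We compare its values at $\varphi_j$ and at $\psi_l+o(1)$, and let $j\to\infty$ and then $l\to\infty$. The energies on $Y$ are continuous along decreasing sequences in $\mathcal E^1(Y,\chi)$. On both sides the expression in parentheses tends to $(n+1)E_0(\psi)-\int\psi\MA_0(\psi)$. The desired inequality follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{existthm}]
We use the following facts about a fixed K\"ahler class. The K-energy is convex along weak geodesics, and cscK metrics minimize it \cite{BB}. Every finite energy potential is a limit of smooth K\"ahler potentials along which the supremum, the energy and the K-energy converge \cite{BDL}. If the K-energy is coercive, the class contains a cscK metric \cite{CC2}.

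Normalize all potentials by $\sup\varphi=0$. By (\ref{beta}),
\begin{equation}\label{ment}
|\cM_\ep(\varphi)-\Ent(\MA_\ep(\varphi))|\le C|E_\ep(\varphi)| .
\end{equation}
Since $\chi_\ep^n\le CV_\ep\Omega$, we have $\cM_\ep(0)\le C_0$. Choose $D>0$ with $a_0D-b_0\ge C_0+2$. We claim that for small $\ep$,
$$\cM_\ep\ge C_0+1\quad\text{on }\{E_\ep=-D\}.$$
Otherwise there are $\ep_j\to0$ and smooth potentials $\varphi_j$ with $E_{\ep_j}(\varphi_j)\to-D$ and $\limsup\cM_{\ep_j}(\varphi_j)\le C_0+1$. Their entropies are bounded by (\ref{ment}). Lemma \ref{lsc} then produces $\psi$ with $E_0(\psi)=-D$ and $\cM_0(\psi)\le C_0+1$, contradicting (\ref{coer}).

Let $\varphi$ be a K\"ahler potential with $E_\ep(\varphi)\le-D$. The weak geodesic from $0$ to $\varphi$ lies between $\varphi$ and $0$, so it preserves the normalization, and $E_\ep$ is affine along it. Convexity and the claim give
$$\cM_\ep(\varphi)\ge C_0+|E_\ep(\varphi)|/D .$$
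Together with (\ref{ment}), this shows that $\cM_\ep$ is coercive. Hence a cscK metric exists. Its potential satisfies $\cM_\ep(\varphi)\le C_0$, so $|E_\ep(\varphi)|<D$, and its entropy is bounded by (\ref{ment}). Its scalar curvature is $\bar R_\ep$, which is bounded.

All parts of Theorem \ref{mainthm} therefore apply. We test the equation $\Delta F=\tr\beta-\bar R_\ep$ with functions in $C_c^\infty(Y^\circ)$ and pass to the limit using (\ref{dettr}). This gives
\begin{equation}\label{limeq}
\Delta_{\omega_Y}F_Y=\tr_{\omega_Y}\beta-\bar R_0 .
\end{equation}
By (\ref{limma}), this is the equation $R(\omega_Y)-\tr_{\omega_Y}\omega_{WP}=\bar R_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{jssthm}]
Here $\beta=-\chi$ and $\bar R_0=-m$. In terms of Aubin's functionals $I$ and $J$ on $Y$, the energy part of $\cM_0$ is
$$-mE_0(\psi)+E_0^\chi(\psi)=E_0(\psi)-\int\psi\MA_0(\psi)=(I-J)(\psi).$$
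When $\sup\psi=0$, this is at least $J(\psi)/m\ge(-E_0(\psi)-C)/m$. The entropy is non-negative, so $\cM_0$ is coercive and Theorem \ref{existthm} applies.

Let $\omega_Y$ be the limit along some sequence $\ep_j\to0$. Equation (\ref{limeq}) becomes
$$\Delta_{\omega_Y}F_Y=m-\tr_{\omega_Y}\chi=\Delta_{\omega_Y}\varphi_Y .$$
Thus $w=F_Y-\varphi_Y$ is a bounded harmonic function on $(Y^\circ,\omega_Y)$. The estimate (\ref{cutoff}) passes to the limit, and so
$$\int_{Y^\circ}\eta_l^2|\nabla w|^2\omega_Y^m\le4\int_{Y^\circ}w^2|\nabla\eta_l|^2\omega_Y^m\le\frac Cl .$$
Hence $w$ is constant. By (\ref{limma}), $\varphi_Y$ solves (\ref{can}) after adding a constant.

Bounded smooth solutions of (\ref{can}) are unique. Indeed, if $\psi_1$ and $\psi_2$ are two of them and $0<s<\frac12$, then $(1-s)\psi_1+s\sigma-\psi_2$ attains its maximum in $Y^\circ$. There $\psi_1+m\log(1-s)\le\psi_2$, so the maximum is at most $Cs$. Letting $s\to0$ gives $\psi_1\le\psi_2$, and the roles can be exchanged.

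Therefore $\omega_Y=\omega_{can}$. The limit does not depend on the sequence, so the convergence in Theorem \ref{mainthm} holds for the whole family $\omega_\ep$.
\end{proof}

\end{document}
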